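# The pluriclosed flow is immortal on every solvmanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Streets–Tian maximal existence conjecture for the pluriclosed flow on all compact solvmanifolds with left-invariant complex structure. The flow exists for all time from every pluriclosed initial metric, invariant or not. This includes all Inoue surfaces. We also prove that a simply connected solvable Lie group with a left-invariant pluriclosed structure is biholomorphic to the product of a bounded homogeneous domain and $\mathbb C^m$.

## 1. Introduction

A Hermitian metric $\omega$ is *pluriclosed*, or SKT, if $\partial\bar\partial\omega=0$. The *pluriclosed flow* of Streets and Tian [ST1] is
$$\partial_t\omega=-\rho_B^{1,1}(\omega),$$
where $\rho_B$ is the Ricci form of the Bismut connection. They conjectured [ST2, Conjecture 5.2] that on a compact complex manifold $M$ the flow exists up to the time
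$$\tau^*=\sup\{t>0:\ \text{the Aeppli class }[\omega(0)]-t\,c_1(M)\text{ contains a metric}\}.$$

### Previous results

For arbitrary initial metrics, the conjecture is known in the following cases.

* Manifolds with a metric of nonpositive bisectional curvature, or with certain globally generated bundles (Streets [S1, S2]).
* Bismut-flat manifolds, and minimal non-Kähler surfaces of nonnegative Kodaira dimension (Garcia-Fernandez–Jordan–Streets [GJS]; see also Barbaro [Ba]).
* Oeljeklaus–Toma manifolds, which include the Inoue surfaces $S^0$ (Streets–Wang [SW]).
* Kähler manifolds (Streets [S3]).

The best previous result for solvmanifolds $\Gamma\backslash G$ is due to Fusi, Stanfield and Vezzoni [FSV]. They give a curvature criterion for holomorphic submersions, which also applies to certain torus bundles. From it they deduce long-time existence when $G$ is nilpotent, when $G$ is almost abelian, and when the nilradical is abelian, $J$-invariant and of codimension two.

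On general solvmanifolds, long-time existence was known only for *invariant* initial metrics, for which the flow is an ODE (Fusi–Lafuente–Stanfield [FLS]).

### New results

Call a compact complex manifold $M$ *of solvable type* if its universal cover is a simply connected solvable Lie group $G$ with a left-invariant complex structure, and the deck transformations preserve some left-invariant Hermitian metric. Every solvmanifold $\Gamma\backslash G$ with left-invariant complex structure is of solvable type. The definition does not require $G$ to be unimodular or the deck group to lie in $G$.

**Theorem A.** *Let $M$ be a compact complex manifold of solvable type. For every pluriclosed metric on $M$, we have $\tau^*=\infty$, and the pluriclosed flow starting at that metric exists on $[0,\infty)$.*

All Inoue surfaces are of solvable type [W, H1], so the following is immediate.

**Corollary.** *On every Inoue surface, the pluriclosed flow exists for all time from every pluriclosed metric.*

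To my knowledge this is new for the surfaces $S^\pm$. Their group has Heisenberg nilradical of codimension one, so it lies in none of the three classes above.

The proof rests on a structure theorem.

**Theorem B.** *Let $G$ be a simply connected solvable Lie group with a left-invariant complex structure that admits a left-invariant pluriclosed metric. There is a closed connected subgroup $F$ such that:*

1. *$D=G/F$ is biholomorphic to a bounded homogeneous domain, possibly a point, and $G\to D$ is holomorphic;*
2. *$G$ is biholomorphic to $D\times\mathbb C^m$, where $2m=\dim F$. In particular, $G$ is Stein.*

*If $G$ is completely solvable, then $F$ is normal and nilpotent of step at most two.*

For Kähler metrics, a product decomposition of this kind is classical [DN]. Hasegawa [H2] conjectured that every left-invariant complex structure on a simply connected unimodular solvable group is Stein. This was recently proved for nilpotent groups [X1] and disproved in general [X2]. Theorem B proves it in the pluriclosed case, without unimodularity.

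We make no claim about the behaviour of the flow as $t\to\infty$.

### Method

Our first estimate resembles an argument of Brienza and Fino [BF, proof of Theorem 2.1(iv)]. They trace the pluriclosed condition over the centre of a $J$-invariant nilradical of codimension two. The trace is a sum of squares, which forces the adjoint action on that centre to be skew-symmetric, and then complex linear.

We take the trace over the whole of an arbitrary solvable Lie algebra. With the scalar curvature formula, this gives a quantitative analogue: the adjoint action on $[\mathfrak g,\mathfrak g]$ is skew-symmetric and compatible with $J$, up to an error controlled by the Bismut scalar curvature (§3).

We use this estimate to solve a pluriclosed analogue of the continuity equation of La Nave and Tian [LT]. The solutions collapse, with bounded Chern curvature, onto a bounded domain (§§4–5). They then serve as barriers for the non-invariant flow (§6).

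The sign of the scalar curvature of solvable groups is also the key to [FLS]. Applying the Schwarz lemma first on a base and then on the total space follows [GJS, SW, FSV]. Unlike those papers, we need no sign or splitting condition on the curvature. Instead we choose the barrier just before the supposed singular time.

## 2. Conventions and quoted results

The complex dimension is $n$. We identify a Hermitian metric $g$ with $\omega=g(J\cdot,\cdot)$. The trace is denoted by $\Lambda=\operatorname{tr}_\omega$, so that $\Lambda\omega=n$. The Lee form $\theta$ is defined by $d\omega^{n-1}=\theta\wedge\omega^{n-1}$. Forms $e^{i_1}\wedge\dots\wedge e^{i_p}$ built from an orthonormal coframe have norm one.

The Bismut–Ricci form is $\rho_B=\frac12\operatorname{tr}(JR^B)$. It is closed, and $\rho_B^{1,1}$ represents $c_1$ in Aeppli cohomology. The torsions of the Chern and Bismut connections are bounded by a constant times $|d\omega|$.

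The letter $C$ always denotes a constant depending only on $n$. We use the following known results.

**(K1)** [AI, IP] Every Hermitian metric satisfies
$$2\Lambda\rho_B=\operatorname{scal}-3\,\delta\theta-2|\theta|^2+\tfrac12|d\omega|^2,$$
where $\operatorname{scal}$ is the Riemannian scalar curvature. If the metric is pluriclosed, the full trace of $dd^c\omega=0$ reads
$$|d\omega|^2=|\theta|^2+\delta\theta .$$

**(K2)** [ST1, ST2] For a pluriclosed metric, $\rho_B^{1,1}=S-Q$. Here $S_{k\bar l}=g^{i\bar j}\Omega_{i\bar jk\bar l}$ is the trace $\Lambda\Omega$ of the Chern curvature $\Omega$, and $Q\ge0$ is a universal quadratic expression in the Chern torsion.

**(K3)** Let $g(t)$ solve the pluriclosed flow, and let $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. For a holomorphic function $\varphi$ and a fixed Hermitian metric $h$,
$$(\partial_t-\Delta)|\partial\varphi|_g^2\le0,\qquad (\partial_t-\Delta)\operatorname{tr}_gh\le g^{i\bar j}g^{k\bar l}\,\Omega^h_{i\bar jk\bar l}.$$
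Both inequalities follow from (K2) and the Bochner formula, applied to the holomorphic sections $\partial\varphi$ and $\mathrm{id}$. See [S1, Lemma 6.2] and [FSV, §2].

**(K4)** [S1]; see also [JS, GJS] and [FSV, §2]. Suppose a solution on a compact manifold is defined on $[0,T)$, with $T<\tau^*$. If $g(t)\ge c\,g(0)$ on $[0,T)$ for some $c>0$, then the solution extends past $T$.

**(K5)** (Nakajima [N, Theorem A]) A Kobayashi hyperbolic manifold on which a solvable Lie group acts transitively by holomorphic transformations is biholomorphic to a bounded homogeneous domain.

We also use the classical fact that connected Lie subgroups of a simply connected solvable Lie group are closed and simply connected.

## 3. A sum-of-squares estimate

In §§3–5, $G$ is a simply connected solvable Lie group with a left-invariant complex structure $J$. Left-invariant tensors are identified with tensors on $\mathfrak g$.

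Fix a left-invariant pluriclosed metric $\omega$. Put $\mathfrak n=[\mathfrak g,\mathfrak g]$ and $\mathfrak a=\mathfrak n^\perp$. For $X\in\mathfrak a$, write
$$\operatorname{ad}_X|_{\mathfrak n}=R_X+\Sigma_X,$$
with $R_X$ skew-symmetric and $\Sigma_X$ symmetric. Extend $R_X$ by zero on $\mathfrak a$, and set $R_X=0$ for $X\in\mathfrak n$. This defines a linear map $R:\mathfrak g\to\mathfrak{so}(\mathfrak g)$. Define
$$b(X,Y)=[X,Y]-R_XY+R_YX,\qquad E=|b|^2+|d\omega|^2. \tag{1}$$
Here $|b|^2=\sum_{i,j}|b(e_i,e_j)|^2$ for an orthonormal basis.

The tensor $b$ equals the bracket on $\mathfrak a\times\mathfrak a$ and on $\mathfrak n\times\mathfrak n$. For $X\in\mathfrak a$ and $Y\in\mathfrak n$, we have $b(X,Y)=\Sigma_XY$. The vector $U$ defined by $\langle U,X\rangle=\operatorname{tr}\operatorname{ad}_X$ therefore satisfies $|U|\le C|b|$.

**Lemma 1.** $-\Lambda\rho_B\ge E/8$.

*Proof.* The scalar curvature of a left-invariant metric is given by [Bes, Chapter 7]
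$$\operatorname{scal}=-\tfrac14\sum_{i,j}|[e_i,e_j]|^2-\tfrac12\sum_i\operatorname{tr}(\operatorname{ad}_{e_i}^2)-|U|^2 .$$
Choose the basis adapted to $\mathfrak a\oplus\mathfrak n$. For $e_i\in\mathfrak n$, the map $\operatorname{ad}_{e_i}$ is nilpotent. For $e_i\in\mathfrak a$, we have $\operatorname{tr}(\operatorname{ad}_{e_i}^2)=|\Sigma_{e_i}|^2-|R_{e_i}|^2$. The terms in $R$ cancel, and
$$\operatorname{scal}+|U|^2=-\tfrac14\big|b|_{\mathfrak a\times\mathfrak a}\big|^2-\tfrac14\big|b|_{\mathfrak n\times\mathfrak n}\big|^2-\sum_{e_i\in\mathfrak a}|\Sigma_{e_i}|^2\le-\tfrac14|b|^2 .$$
Since $\theta$ is left-invariant, $\delta\theta=\theta(U)$. Combining the two identities in (K1) gives
$$2\Lambda\rho_B=\operatorname{scal}-2\delta\theta-|\theta|^2-\tfrac12|d\omega|^2=(\operatorname{scal}+|U|^2)-|U+\theta^\sharp|^2-\tfrac12|d\omega|^2 .$$
The right side is at most $-E/4$. ∎

Let $\nabla^0$ be the left-invariant connection $\nabla^0_XY=R_XY$. It is metric, and its torsion is $-b$. The difference of two metric connections is a universal linear function of the difference of their torsions. Hence the Chern and Bismut connections satisfy
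$$\nabla^{Ch}=\nabla^0+B,\qquad \nabla^{B}=\nabla^0+B',\qquad |B|+|B'|\le C\sqrt E. \tag{2}$$
Since $R_X+B'_X$ commutes with $J$, it follows that
$$|[R_X,J]|\le C\sqrt E\,|X|. \tag{3}$$

**Lemma 2.** *There is a left-invariant 1-form $\eta$ with $\rho_B=d\eta$ and $|\eta|\le C\sqrt E$.*

*Proof.* Put $\eta(X)=\frac12\operatorname{tr}(JB'_X)$. The endomorphisms $\nabla^B_X$ of $\mathfrak g$ commute with $J$, so $\operatorname{tr}(J[\nabla^B_X,\nabla^B_Y])=0$. Since $R_{[X,Y]}=0$,
$$\rho_B(X,Y)=-\tfrac12\operatorname{tr}\big(J\nabla^B_{[X,Y]}\big)=-\eta([X,Y])=d\eta(X,Y).$$
The bound follows from (2). ∎

The quantity $E$ does not control $R$, so it does not bound the structure constants. Nevertheless we can bound the curvature.

**Lemma 3.** *The Chern curvature satisfies $|\Omega|\le C\big(|\rho_B^{1,1}|+E\big)$.*

*Proof.* By (K2), it suffices to prove $|\Omega|\le C(|\Lambda\Omega|+E)$. This is trivial for $n=1$, so let $n\ge2$.

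The curvature of $\nabla^0$ is $\Omega^0(X,Y)=[R_X,R_Y]$. For $X,Y\in\mathfrak a$, the Jacobi identity gives
$$[R_X+\Sigma_X,\,R_Y+\Sigma_Y]=b(b(X,Y),\cdot)\quad\text{on }\mathfrak n .$$
The skew part of the left side is $[R_X,R_Y]+[\Sigma_X,\Sigma_Y]$. Hence $|\Omega^0|\le CE$.

Use the invariant inner product $-\operatorname{tr}(AA')$ on $\mathfrak{so}(\mathfrak g)$. Since $\Omega$ is a real form of type $(1,1)$, we have the standard pointwise identity
$$\langle\Omega\wedge\Omega\rangle\wedge\frac{\omega^{n-2}}{(n-2)!}=\big(|\Lambda\Omega|^2-|\Omega|^2\big)\,\mathrm{vol}. \tag{4}$$
The Chern–Simons formula gives
$$\langle\Omega\wedge\Omega\rangle=\langle\Omega^0\wedge\Omega^0\rangle+d\chi,\qquad \chi=\big\langle B\wedge(\Omega+\Omega^0-\tfrac13B\wedge B)\big\rangle .$$
The 3-form $\chi$ is left-invariant, and $|\chi|\le C\sqrt E\,(|\Omega|+E)$.

Every left-invariant $(2n-1)$-form can be written as $\psi=\iota_X\mathrm{vol}$ with $X\in\mathfrak g$. Then $d\psi=-\langle U,X\rangle\mathrm{vol}$, so $|d\psi|\le C\sqrt E\,|\psi|$. Applying this to $\psi=\chi\wedge\omega^{n-2}$, we get
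$$|d\chi\wedge\omega^{n-2}|\le|d(\chi\wedge\omega^{n-2})|+|\chi\wedge d(\omega^{n-2})|\le CE\,(|\Omega|+E).$$
Now (4) yields $|\Omega|^2\le|\Lambda\Omega|^2+CE|\Omega|+CE^2$, which implies the claim. ∎

## 4. Collapse with bounded curvature

**Proposition 4.** *Let $L$ be a group of biholomorphisms of $G$ that contains the left translations and preserves a pluriclosed metric $\omega_*$. For every $\varepsilon\in(0,1]$ there is an $L$-invariant pluriclosed metric $\omega_\varepsilon$ with*
$$\omega_\varepsilon=\varepsilon\omega_*-\rho_B^{1,1}(\omega_\varepsilon). \tag{5}$$
*There is a constant $C_1$, independent of $\varepsilon$, such that*
$$\omega_\varepsilon\le C_1\omega_*,\qquad E(\omega_\varepsilon)\le8n,\qquad |\Omega(\omega_\varepsilon)|_{\omega_\varepsilon}\le C .$$

*Proof.* Let $V$ be the finite-dimensional space of $L$-invariant, $\partial\bar\partial$-closed, real $(1,1)$-forms. Let $V_+\subset V$ be the open cone of metrics. The $(1,1)$-part of a closed 2-form is $\partial\bar\partial$-closed. Thus
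$$\Phi_s(\omega)=\omega+s\rho_B^{1,1}(\omega)-\varepsilon\omega_*,\qquad s\in[0,1],$$
is a continuous family of maps $V_+\to V$.

Suppose $\Phi_s(\omega)=0$. Taking the trace with respect to $\omega$ and using Lemma 1 gives
$$\varepsilon\operatorname{tr}_\omega\omega_*+sE/8\le n .$$
Therefore
$$\omega\ge\frac\varepsilon n\,\omega_*,\qquad sE\le8n. \tag{6}$$

For an upper bound, let $\lambda$ be the maximum of $|X|_\omega$ over $\omega_*$-unit vectors, attained at $X$. By Lemma 2 and (6),
$$\lambda^2=\omega(X,JX)=\varepsilon+s\,\eta([X,JX])\le1+C\,\big|[X,JX]\big|_\omega\le1+C_0\lambda ,$$
where $C_0$ depends only on $(\mathfrak g,J,\omega_*)$. Hence $\omega\le C_1\omega_*$, with $C_1\ge1$ independent of $s$ and $\varepsilon$.

Consider the bounded open set
$$\mathcal O=\Big\{\omega\in V:\ \frac{\varepsilon}{2n}\,\omega_*<\omega<2C_1\omega_*\Big\}.$$
Its closure lies in $V_+$, and no $\Phi_s$ vanishes on its boundary. The map $\Phi_0$ is a translation whose zero lies in $\mathcal O$, so it has Brouwer degree one. By homotopy invariance, $\Phi_1$ has a zero $\omega_\varepsilon$.

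By (6), $E(\omega_\varepsilon)\le8n$ and $0<\varepsilon\omega_*\le n\omega_\varepsilon$. Equation (5) then gives $|\rho_B^{1,1}(\omega_\varepsilon)|_{\omega_\varepsilon}\le C$. Lemma 3 bounds the curvature. ∎

## 5. The limit is a bounded domain

Let $\eta_\varepsilon$ be the form given by Lemma 2 for $\omega_\varepsilon$. By Proposition 4, both $\omega_\varepsilon$ and $\eta_\varepsilon$ are bounded with respect to $\omega_*$. Choose $\varepsilon_k\to0$ such that
$$\omega_k:=\omega_{\varepsilon_k}\to\sigma,\qquad\eta_{\varepsilon_k}\to\eta .$$
The form $\sigma$ is $L$-invariant and semipositive. By (5) and Lemma 2,
$$\sigma=-(d\eta)^{1,1},\qquad|\eta(X)|\le C|X|_\sigma . \tag{7}$$

Let $\mathfrak f=\{X\in\mathfrak g:|X|_\sigma=0\}$. This is a $J$-invariant subspace, and $\sigma$ makes $W=\mathfrak g/\mathfrak f$ a Hermitian vector space. An index $k$ will indicate that an object is taken with respect to $\omega_k$.

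**Lemma 5.** *The space $\mathfrak f$ is a subalgebra. For $X\in\mathfrak f$:*

1. *the endomorphism $A_X$ of $W$ induced by $\operatorname{ad}_X$ is skew-symmetric and commutes with $J$;*
2. *$\eta(X)=0$ and $\eta([X,\mathfrak g])=0$;*
3. *all eigenvalues of $\operatorname{ad}_X$ on $\mathfrak g_{\mathbb C}$ have zero real part.*

*Proof.* For any $X\in\mathfrak g$, definition (1) and the bound $E\le8n$ give
$$\big|(\operatorname{ad}_X-R^k_X)|_{\mathfrak n}\big|_k\le C|X|_k . \tag{8}$$
Since $\operatorname{tr}(\operatorname{ad}_X^2)=\operatorname{tr}\big((\operatorname{ad}_X|_{\mathfrak n})^2\big)$, it follows that
$$|R_X^k|_k^2\le-\operatorname{tr}(\operatorname{ad}_X^2)+C|X|_k\,|R^k_X|_k+C|X|_k^2 . \tag{9}$$
The trace does not depend on $k$, and $|X|_k$ is bounded. So $|R_X^k|_k$ is bounded for each fixed $X\in\mathfrak g$.

Now let $X\in\mathfrak f$ and $Y\in\mathfrak g$. Since $|X|_k\to0$,
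$$\big|[X,Y]-R_X^kY\big|_k=\big|b_k(X,Y)-R^k_YX\big|_k\longrightarrow0 . \tag{10}$$
If also $Y\in\mathfrak f$, then $|R^k_XY|_k\to0$, so $[X,Y]\in\mathfrak f$. Thus $\mathfrak f$ is a subalgebra.

For general $Y$, (10) and the skew-symmetry of $R_X^k$ give $\langle[X,Y],Y\rangle_\sigma=0$. By (10) and (3), we also have $|[X,JY]-J[X,Y]|_\sigma=0$. This proves part 1.

By (7), $\eta$ vanishes on $\mathfrak f$. So $\eta=\langle v,\cdot\rangle_\sigma$ for some $v\in W$. The operators $A_X$, for $X\in\mathfrak f$, form a solvable subalgebra of $\mathfrak u(W)$, and therefore commute. For $X\in\mathfrak f$ and $Y\in\mathfrak g$, equation (7) gives
$$0=2\sigma(X,Y)=\eta([X,Y])+\eta([JX,JY]).$$
This says that $A_Xv=JA_{JX}v$. A product of three commuting skew operators is skew, so
$$|A_Xv|^2=-\langle A_XJA_{JX}v,v\rangle=0 .$$
This proves part 2.

Finally, the nonzero eigenvalues of $\operatorname{ad}_X$ are eigenvalues of $\operatorname{ad}_X|_{\mathfrak n}$. By (8), their real parts have absolute value at most $C|X|_k$, which tends to zero. This proves part 3. ∎

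Let $F\subset G$ be the connected subgroup with Lie algebra $\mathfrak f$. It is closed. Let $\pi:G\to D=G/F$ be the projection.

By Lemma 5, the tensors $J$, $\sigma$ and $\eta$ descend to $G$-invariant tensors on $D$. The Nijenhuis tensors of $G$ and $D$ are $\pi$-related, so $D$ is a complex manifold and $\pi$ is holomorphic. On $D$, the form $\sigma$ is a homogeneous Hermitian metric, hence complete, and (7) still holds.

**Proposition 6.** *$D$ is a point or is biholomorphic to a bounded homogeneous domain.*

*Proof.* We claim that $|u'(0)|_\sigma$ is uniformly bounded over all holomorphic maps $u$ from the unit disc to $D$.

Suppose not. Brody's reparametrization lemma [Br] gives holomorphic maps $u_j$ from discs of radii tending to infinity into $D$, with $|u_j'(0)|_\sigma=1$ and $|u_j'|_\sigma\le2$. After composing with elements of $G$, we may assume that $u_j(0)$ is independent of $j$. By completeness and the Arzelà–Ascoli theorem, a subsequence converges to a nonconstant holomorphic map $u:\mathbb C\to D$.

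We apply Ahlfors' length–area argument. Put $a(r)=\int_{|z|<r}u^*\sigma>0$, and let $\ell(r)$ be the length of the curve $u|_{|z|=r}$. By (7), $u^*\sigma=-d(u^*\eta)$, so Stokes' theorem gives $a(r)\le C\ell(r)$. The Cauchy–Schwarz inequality gives $\ell(r)^2\le2\pi r\,a'(r)$. Hence
$$\Big(-\frac1a\Big)'\ge\frac1{Cr}.$$
Integrating, $1/a(1)\ge C^{-1}\log r$ for all $r>1$. This is absurd, and the claim follows.

By the claim, the Kobayashi pseudodistance dominates a positive multiple of the distance of $\sigma$. So $D$ is hyperbolic, and (K5) applies. ∎

## 6. Proof of Theorem A

Write $M=\Gamma\backslash G$, where $\Gamma$ is the deck group. Let $g(t)$, $t\in[0,T)$, be the maximal solution with the given initial metric $\omega(0)$. We use the same notation for lifts to $G$.

**Step 1: the barriers.** Let $L$ be the group of holomorphic isometries of a left-invariant Hermitian metric preserved by $\Gamma$. It is a Lie group that contains $\Gamma$ and the left translations, and it acts on $G$ with compact stabilizers. Thus $\Gamma$ is a cocompact lattice in $L$, and $\Gamma\backslash L$ has a right-invariant probability measure $\mu$.

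As in Belgun's symmetrization [Bel], the form
$$\omega_*=\int_{\Gamma\backslash L}l^*\omega(0)\,d\mu(l)$$
is an $L$-invariant pluriclosed metric. Apply §§4–5 to $L$ and $\omega_*$. The forms $\omega_k$ and $\sigma$ descend to $M$, and $\omega_k\to\sigma$ uniformly on $M$.

By (5), the Aeppli class $[\omega(0)]-t\,c_1(M)$ contains the form
$$\omega(0)-t\varepsilon_k\omega_*+t\omega_k .$$
For fixed $t>0$, this form is positive when $k$ is large. Hence $\tau^*=\infty$.

**Step 2: there is a constant $K$ with $\operatorname{tr}_{g(t)}\sigma\le K$ on $M\times[0,T)$.** This is trivial if $D$ is a point, so assume $d=\dim_{\mathbb C}D>0$.

Let $\mathcal H$ be the set of holomorphic functions $\varphi$ on $G$ with $|\varphi|\le1$. By Montel's theorem, it is compact for locally uniform convergence. The function
$$w(\varphi,x,t)=|\partial\varphi|^2_{g(t)}(x)$$
is continuous, and $w(\varphi\circ\gamma^{-1},\gamma x,t)=w(\varphi,x,t)$ for $\gamma\in\Gamma$.

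Fix $T'<T$ and $\delta>0$. Since $M$ is compact, $w-\delta t$ attains its maximum on $\mathcal H\times G\times[0,T']$. For each fixed $\varphi$, (K3) gives $(\partial_t-\Delta)(w-\delta t)<0$. So the maximum is attained at $t=0$. Letting $\delta\to0$ and $T'\to T$, we obtain
$$w\le w_0:=\max w(\cdot,\cdot,0)<\infty .$$

By Proposition 6, we can realize $D$ as a domain in the unit polydisc of $\mathbb C^d$. Let $\varphi_1,\dots,\varphi_d\in\mathcal H$ be the components of $\pi$. At the identity of $G$,
$$\sigma\le C_2\sum_j i\,\partial\varphi_j\wedge\overline{\partial\varphi_j}$$
for some constant $C_2$. By left invariance, the same inequality holds at any $x\in G$, with $\varphi_j$ replaced by $y\mapsto\varphi_j(x^{-1}y)$. These translates also belong to $\mathcal H$. Taking the trace gives $\operatorname{tr}_{g(t)}\sigma\le C_2\,d\,w_0=:K$.

**Step 3: a lower bound for the metric.** Put $u_k=\operatorname{tr}_{g(t)}\omega_k$. By (K3) and the curvature bound in Proposition 4,
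$$(\partial_t-\Delta)u_k\le\kappa\,u_k^2, \tag{11}$$
where $\kappa>0$ depends only on $n$.

Suppose $T<\infty$. First choose $t_0\in[0,T)$ with
$$T-t_0\le\frac1{2\kappa(K+1)} .$$
The metric $g(t_0)$ is now fixed, and $\omega_k\to\sigma$ uniformly. By Step 2, we can choose $k$ so that $u_k(\cdot,t_0)\le K+1$ on $M$. The maximum principle applied to (11) gives
$$u_k(\cdot,t)\le\frac{K+1}{1-\kappa(K+1)(t-t_0)}\le2(K+1)\qquad\text{for }t\in[t_0,T).$$

Hence $\omega(t)\ge\omega_k/(2K+2)$ on $[t_0,T)$. Since $\omega_k$ is a fixed metric on $M$, there is $c>0$ with $g(t)\ge c\,g(0)$ on $[0,T)$. By (K4), the solution extends past $T$. This contradicts maximality, so $T=\infty$. ∎

## 7. Proof of Theorem B

Apply §§4–5 with $L=G$. Proposition 6 gives part 1.

For part 2, we use the classical orbit map into a homogeneous space of the complexified group. Let $G^c$ be the simply connected complex group with Lie algebra $\mathfrak g_{\mathbb C}$. It contains $G$. By part 1 of Lemma 5, the subspace $\mathfrak p=\mathfrak g^{0,1}+\mathfrak f_{\mathbb C}$ is a subalgebra.

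**A tower of affine lines.** By Lie's theorem, $\mathfrak g_{\mathbb C}$ has a complete flag of ideals $(I_l)$. List the subalgebras $\mathfrak g^{0,1}+(\mathfrak p\cap I_l)$, followed by the subalgebras $\mathfrak p+I_l$, and delete repetitions. This gives a chain
$$\mathfrak g^{0,1}=\mathfrak p_0\subset\dots\subset\mathfrak p_m=\mathfrak p\subset\dots\subset\mathfrak p_n=\mathfrak g_{\mathbb C}$$
whose steps have codimension one. Let $P_j\subset G^c$ be the corresponding connected subgroups.

By construction, $\mathfrak p_j$ has ideals $\mathfrak i'\subset\mathfrak i=\mathfrak i'\oplus\mathbb CZ_j$ with
$$\mathfrak i'\subset\mathfrak p_{j-1},\qquad \mathfrak p_j=\mathfrak p_{j-1}\oplus\mathbb CZ_j .$$
The normal subgroup of $P_j$ with Lie algebra $\mathfrak i'$ acts trivially on $P_j/P_{j-1}$. The one with Lie algebra $\mathfrak i$ has only open orbits, so it acts transitively. Since $P_j/P_{j-1}$ is simply connected, the map
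$$z\mapsto\exp(zZ_j)P_{j-1}$$
is a biholomorphism $\mathbb C\to P_j/P_{j-1}$.

In this coordinate, $p\in P_j$ acts by
$$z\mapsto\alpha_j(p)z+\beta_j(p), \tag{12}$$
where $\alpha_j(p)$ is the eigenvalue of $\operatorname{Ad}_p$ on $\mathfrak i/\mathfrak i'$.

It also follows that $(z,p)\mapsto\exp(zZ_j)p$ is a biholomorphism $\mathbb C\times P_{j-1}\to P_j$. Iterating, we can identify $G^c/P_0\to G^c/P_m$ with the projection $\mathbb C^{n-m}\times\mathbb C^m\to\mathbb C^{n-m}$.

**The fibres.** The orbit map $\iota:G\to G^c/P_0$ is holomorphic, because it is equivariant and $\mathfrak g\to\mathfrak g_{\mathbb C}/\mathfrak g^{0,1}$ is complex linear. We claim that it maps $F$ bijectively onto $P_m/P_0$.

For $j\le m$, let $F_j$ be the connected subgroup with Lie algebra $\mathfrak f_j=\mathfrak g\cap\mathfrak p_j$. As real vector spaces, $\mathfrak g_{\mathbb C}=\mathfrak g\oplus\mathfrak g^{0,1}$, so $\mathfrak p_j=\mathfrak f_j\oplus\mathfrak g^{0,1}$. Thus $F_0$ is trivial, $F_m=F$, and the $F_j$-orbit of the base point of $P_j/P_{j-1}\cong\mathbb C$ is open.

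By part 3 of Lemma 5, $|\alpha_j|=1$ on $F_j$. So, by (12), $F_j$ acts on $\mathbb C$ by Euclidean isometries. An open orbit of a group of isometries contains a ball of fixed radius about each of its points, so this orbit is all of $\mathbb C$.

Since $\mathbb C$ is simply connected, the stabilizer is connected, and therefore equals $F_{j-1}$. Hence $F_j/F_{j-1}\to P_j/P_{j-1}$ is bijective. By induction on $j$, the map $F_j\to P_j/P_0$ is bijective. This proves the claim.

By equivariance, $\iota$ maps each fibre $xF$ of $\pi$ bijectively onto a fibre of $G^c/P_0\to G^c/P_m$. Therefore
$$(\pi,\ \mathrm{pr}_{\mathbb C^m}\circ\iota):G\longrightarrow D\times\mathbb C^m$$
is a holomorphic bijection, and hence a biholomorphism. Bounded homogeneous domains are Stein, so $G$ is Stein.

**The completely solvable case.** Here every $\operatorname{ad}_X$ has real eigenvalues, so $\operatorname{tr}(\operatorname{ad}_X^2)\ge0$. Then (9) gives $|R^k_X|_k\le C|X|_k$, and (10) shows that $\mathfrak f$ is an ideal.

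By part 3 of Lemma 5, $\operatorname{ad}_X$ is nilpotent for $X\in\mathfrak f$. So $\mathfrak f$ is a nilpotent Lie algebra, and the restriction of $\omega_*$ to it is pluriclosed. By Arroyo and Nicolini [AN], a nilpotent Lie algebra with a pluriclosed structure has step at most two. ∎
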